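\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\title[A characterization of $3$-manifold groups]{Virtually poly-free $\PD_3$ groups are $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $3$-dimensional Poincar\'e duality group is the fundamental group of a closed aspherical $3$-manifold whenever it is virtually locally indicable. Since Sun proved that $3$-manifold groups are virtually poly-free, this gives an algebraic characterization of closed aspherical $3$-manifold groups. We also solve Wall's realization problem for orientable $\PD_3$ pairs with non-empty boundary or positive first Betti number, provided that the group ring embeds in a division ring. The proof extends Scott's coherence theorem to these groups, and then constructs a Haken hierarchy.
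\end{abstract}

\maketitle

\section{Introduction}

A long list of algebraic properties is now known to hold for all $3$-manifold groups. Much less is known about which algebraic properties force a group to come from a $3$-manifold.

The basic necessary condition is Poincar\'e duality. A group $G$ is a {\it $\PD_3$ group} if it is of type $\FP$ over $\Z$, and $H^i(G;\Z G)$ is $\Z$ for $i=3$ and zero otherwise. It is {\it orientable} if $G$ acts trivially on this copy of $\Z$. Finite presentability is not assumed. Wall's problem asks whether every $\PD_3$ group is the fundamental group of a closed aspherical $3$-manifold; see the surveys \cite{Wall2,Hil}.

The analogous question has a positive answer in dimension $2$ (\cite{EM,EL}), and a counterexample in dimension $4$ was recently announced (\cite{OAI}). In dimension $3$, the answer is known to be positive if $G$ maps onto $\Z$ with finitely generated kernel (see \cite{Hil}), if $G$ has an infinite cyclic normal subgroup (\cite{Bow}), if $G$ is hyperbolic and cubulated (\cite{Mar,Hai}), or if $G$ is virtually RFRS and its first $L^2$-Betti number vanishes (\cite{Kie}). None of these conditions is necessary: all of them fail for graph $3$-manifolds that are not virtually fibered.

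Our point of departure is a recent theorem of Sun, whose main new case is that of these graph $3$-manifolds. Recall that a group is {\it poly-free} if it has a finite subnormal series whose quotients are free groups of arbitrary rank.

\begin{theorem}[{\cite[Corollary 1.3]{Sun}}]\label{sun}
Every finitely generated $3$-manifold group is virtually poly-free.
\end{theorem}

We prove that the converse holds among $\PD_3$ groups. A group is {\it indicable} if it maps onto $\Z$, and {\it locally indicable} if its non-trivial finitely generated subgroups are indicable. It is {\it almost coherent} if its finitely generated subgroups are of type $\FP_2$.

\begin{theorem}\label{main}
For a $\PD_3$ group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is the fundamental group of a closed aspherical $3$-manifold.
\item $G$ is virtually poly-free.
\item $G$ is virtually locally indicable.
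\item $G$ is almost coherent and virtually indicable.
\item $G$ is linear over $\mathbb{C}$ and virtually indicable.
\end{enumerate}
\end{theorem}

The new content is that each of (2)--(5) implies (1). That $3$-manifold groups are linear is a recent theorem of Wise \cite{Wise} and Wu--Ye \cite{WY}, which we use only for (1)$\Rightarrow$(5). RFRS groups and bi-orderable groups are locally indicable, and special groups are virtually RFRS. So Kielak's criterion holds without the hypothesis on $L^2$-Betti numbers.

\begin{corollary}
A $\PD_3$ group that is virtually RFRS, virtually special, or virtually bi-orderable is the fundamental group of a closed aspherical $3$-manifold.
\end{corollary}

We also treat $\PD_3$ pairs in the sense of Bieri--Eckmann \cite{BE}, which model $3$-manifolds with incompressible boundary. The hypothesis on the group ring in the next two theorems holds for all locally indicable groups, by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}.

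\begin{theorem}\label{pairs}
Let $(A,\{S_1,\dots,S_k\})$ be an orientable $\PD_3$ pair such that $\Z A$ embeds in a division ring. Suppose that $k\geq 1$ or that $A$ is indicable. Then $A=\pi_1(M)$ for a compact aspherical $3$-manifold $M$ with incompressible boundary, whose boundary subgroups are $S_1,\dots,S_k$.
\end{theorem}

\begin{theorem}\label{scott}
Let $H$ be a finitely generated subgroup of infinite index in an orientable $\PD_3$ group. If $\Z H$ embeds in a division ring, then $H$ is the fundamental group of a compact $3$-manifold. In particular, $H$ is finitely presented.
\end{theorem}

Theorem \ref{scott} is an analogue of Scott's coherence theorem \cite{Sco}. Theorem \ref{pairs} yields an algebraic characterization of knot groups.

\begin{corollary}\label{knots}
A group $A$ is the group of a non-trivial knot in $S^3$ if and only if it is locally indicable and has a subgroup $S\cong\Z^2$, such that $(A,\{S\})$ is an orientable $\PD_3$ pair and $A$ is normally generated by one element of $S$.
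\end{corollary}

We do not solve Wall's problem in full. By Theorem \ref{main}, what remains is exactly to decide whether all $\PD_3$ groups are almost coherent and virtually indicable.

The proofs have two main new steps. The first is Theorem \ref{fp2}, which gives almost coherence by combining a dimension count over a division ring with coarse Alexander duality and accessibility. Division rings were used to prove coherence, by a different argument, in the work of Jaikin-Zapirain and Linton on one-relator groups \cite{JLi}. Given almost coherence, a theorem of Kapovich--Kleiner \cite{KK} supplies surface subgroups; see \cite{BB} for earlier work on almost coherent $\PD_3$ groups. These subgroups behave like immersed surfaces. The second step, Proposition \ref{technical}, produces one that behaves like an embedded surface. We apply it to doubles in order to cut Poincar\'e pairs along surfaces with boundary, and show that the cutting terminates.

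Section \ref{prelim} collects background on Poincar\'e pairs and on the coarse geometry of subgroups. Sections \ref{coherence} and \ref{walls} contain the two steps above. In Section \ref{cutting} we cut Poincar\'e pairs, and in Section \ref{hierarchy} we realize them by manifolds. The results stated above are deduced in Section \ref{final}.

\section{Preliminary on Poincar\'e duality groups}\label{prelim}

A {\it surface group} is the fundamental group of a closed orientable surface of positive genus. Groups act on trees without inversions unless we say otherwise. By the theorems of Grushko and Stallings, a finitely generated torsion-free group is a free product of a free group and finitely many one-ended groups, which we call its {\it one-ended factors}.

\subsection{Poincar\'e pairs}\label{pairsection}
We need to allow compressible boundary, so we work with spaces.

\begin{definition}
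A {\it Poincar\'e pair} $(K,\Sigma)$ consists of a connected aspherical CW complex $K$, a closed oriented surface $\Sigma$ (possibly empty or disconnected), a map $\Sigma\to K$, and a class $\mu\in H_3(K,\Sigma;\Z)$ with $\partial\mu=[\Sigma]$, such that
$$\cap\,\mu:H^i(K;\mathcal{M})\to H_{3-i}(K,\Sigma;\mathcal{M})$$
is an isomorphism for all $i$ and all local systems $\mathcal{M}$. The pair is {\it realizable} if there are a compact $3$-manifold $M$ with $\partial M=\Sigma$ and a homotopy equivalence $M\to K$ extending $\Sigma\to K$.
\end{definition}

We turn maps into inclusions by mapping cylinders without further comment. Let $A=\pi_1(K)$, and let $\tilde\Sigma$ be the preimage of $\Sigma$ in the universal cover. Duality implies that $A$ has finite cohomological dimension and that its cohomology commutes with direct limits. So $A$ is torsion-free and of type $\FP$. It also gives
$$H_2(\tilde\Sigma)\cong H^0(A;\Z A),\qquad H_1(\tilde\Sigma)\cong H^1(A;\Z A).$$
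If $A=1$, then $\Sigma$ is a sphere and the pair is realized by a ball. If $A\ne1$, then $\tilde\Sigma$ has no compact component, and in particular $\Sigma$ contains no sphere.

We call the pair {\it incompressible} if $A\neq 1$ and each component of $\Sigma$ is $\pi_1$-injective. By \cite{BE,EM,EL}, incompressible pairs are the same as orientable $\PD_3$ pairs of groups. We use two facts from \cite{BE}.
\begin{itemize}
\item The double of an orientable $\PD_3$ pair along its non-empty boundary is an orientable $\PD_3$ group.
\item For $k\geq1$, $(A,\{S_1,\dots,S_k\})$ is an orientable $\PD_3$ pair if and only if $A$ is a $2$-dimensional duality group with dualizing module $\ker(\bigoplus_i\Z[A/S_i]\to\Z)$.
\end{itemize}

The next lemma converts an action on a tree into a decomposition of a pair. Its last step is Wall's splitting argument from \cite{Wall1}.

\begin{lemma}\label{cut}
Let $(K,\Sigma)$ be a Poincar\'e pair, and let $A=\pi_1(K)$ act on a tree $T$ with one orbit of edges and no global fixed point. Fix an edge $e$ with stabilizer $A_e$, and suppose that the following hold.
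\begin{enumerate}
\item $A_e$ acts freely and properly on a contractible surface $\Omega$, possibly with boundary.
\item There are a closed $1$-submanifold $\gamma\subset\Sigma$, possibly empty, with a collar $\gamma\times[0,1]$, and an equivariant map $\tilde\Sigma\to T$. This map projects each lifted component of the collar onto an edge, and sends each complementary piece to a vertex.
\item The part of the preimage of $\gamma$ in $\tilde\Sigma$ lying over $e$ is $A_e$-equivariantly homeomorphic to $\partial\Omega$.
\end{enumerate}
Then $F=\Omega/A_e$ is compact and orientable, and $K$ is homotopy equivalent relative to $\Sigma$ to $K_0\cup(F\times[0,1])$, with $\gamma\times[0,1]=\partial F\times[0,1]$. The components of $K_0$ form Poincar\'e pairs, whose groups are vertex stabilizers of $T$ and whose total boundary is
$$\Sigma_0=\big(\Sigma\setminus(\gamma\times(0,1))\big)\cup\big(F\times\{0,1\}\big).$$
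If these pairs are realizable, then so is $(K,\Sigma)$.
\end{lemma}

We call these pairs the {\it pieces} obtained by {\it cutting along $F$}. Their groups have infinite index in $A$.

\begin{proof}
Build a tree of contractible spaces over $T$ with a free $A$-action, using $\Omega\times[0,1]$ over $e$. By (3), we can identify the lifted collars equivariantly with the translates of $\partial\Omega\times[0,1]$. This extends equivariantly over the rest of $\tilde\Sigma$, with values in the vertex spaces, because the vertex spaces are contractible. Equivariant maps from $\tilde\Sigma$ to a contractible $A$-space are unique up to equivariant homotopy. So the quotient $K_0\cup(F\times[0,1])$ is homotopy equivalent to $K$ relative to $\Sigma$.

By excision, $\mu$ determines classes $\mu_0\in H_3(K_0,\Sigma_0)$ and $\nu\in H_2(F,\partial F)$. Let $E$ be the edge set of $T$, oriented invariantly. Let $\tau\in H^1(K;\Z[E])$ be the class that records the signed edges crossed by a path in the universal cover. It is the image of the Thom class of $F\times[0,1]$, so $\tau\cap\mu$ is, up to sign, the image of $\nu$ in $H_2(K,\Sigma;\Z[E])$.

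If a prime $p$ divides $\nu$, then by duality $\tau$ vanishes modulo $p$. For a vertex $v$, there is then a finite mod $p$ chain $c$ with $[v,gv]=gc-c$ for all $g\in A$. The $0$-chain $v-\partial c$ is non-zero and invariant, so $A$ has a finite orbit in $T$ and hence a fixed point. This contradiction shows that no prime divides $\nu$. Thus $F$ is compact and orientable with fundamental class $\nu$, and $\partial\mu_0$ is a fundamental class of $\Sigma_0$.

Cap product maps the cohomology sequence of $(K,K_0)$ to the sequence
$$\cdots\to H_{3-i}(F\times[0,1],\partial F\times[0,1])\to H_{3-i}(K,\Sigma)\to H_{3-i}(K_0,\Sigma_0)\to\cdots.$$
By duality for $F$ and the five lemma, $\cap\,\mu_0$ is an isomorphism for all local systems restricted from $K$. Every module over a vertex group is a direct summand of the restriction of its induced module. So the components of $K_0$ form Poincar\'e pairs. If they are realizable, we glue $F\times[0,1]$ to their realizations.
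\end{proof}

\subsection{Coarse geometry of subgroups}\label{coarse}
Let $G$ be an orientable $\PD_3$ group, and let $\Gamma$ contain $G$ as a normal subgroup of finite index. We take $\Gamma=G$ unless another group is specified. Let $X$ be the $2$-skeleton of a connected Rips complex of $\Gamma$ with $H_1(X)=0$, which exists since $\Gamma$ is of type $\FP_2$. Its vertex set is $\Gamma$, with the metric of the $1$-skeleton. The group $G$ acts freely and cocompactly on $X$, and $X$ is one-ended.

Let $H<G$. A set of cells is {\it $H$-finite} if it meets only finitely many $H$-orbits. Duality and Shapiro's lemma give
\begin{equation}\label{htwo}
H_2(H;\Z)\cong H^1(G;\Z[G/H])\cong H^1_c(H\backslash X;\Z).
\end{equation}
Thus a class in $H_2(H)$ is represented by an $H$-invariant $1$-cocycle on $X$ with $H$-finite support. This cocycle is unique up to the coboundary of an $H$-invariant function with $H$-finite support. For $H<H'$, the map $H_2(H)\to H_2(H')$ sums the translates of a cocycle over $H'/H$.

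We use the following standard fact about {\it coarse intersections}: if $H,H'<\Gamma$, then the intersection of bounded neighborhoods of $H$ and $H'$ lies in a bounded neighborhood of $H\cap H'$.

The {\it depth} of a vertex is its distance from $H$. Let $N_R$ and $Y_R$ be the full subcomplexes of $X$ on the vertices of depth at most $R$ and greater than $R$, respectively. A component of $Y_R$ is {\it deep} if it has vertices of arbitrarily large depth.

Extend the chain complex of $X$ to a resolution $C_*$ of $\Z$ by finitely generated free $\Z G$-modules. We place the new basis elements equivariantly at vertices of $X$, so that they also have depths. Let $C^*$ be the complex of finitely supported cochains. Since $G$ is an orientable $\PD_3$ group, there are mutually inverse equivariant chain homotopy equivalences
$$\Phi:C^{3-*}\to C_*,\qquad \Psi:C_*\to C^{3-*}.$$
Write $1-\Phi\Psi=\partial\sigma+\sigma\partial$. In each degree, these maps, the homotopies and the differentials move supports by a bounded distance, so they change depth by a bounded amount. If $z$ is a $1$-cycle, then $\Psi z=\delta\alpha$ for some $\alpha\in C^1$, and for every such $\alpha$ we have
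\begin{equation}\label{fill}
z=\partial(\Phi\alpha+\sigma z).
\end{equation}

The next result is due to Kapovich and Kleiner \cite{KK}. We include the argument in the form that we need.

\begin{proposition}\label{kk}
Let $H<G$ be one-ended, of type $\FP_2$, and of infinite index. For all large $R$, the following hold.
\begin{enumerate}
\item The union of the components of $Y_R$ that are not deep has bounded depth. For $R'\geq R$, each deep component of $Y_R$ contains exactly one deep component of $Y_{R'}$.
\item If $\mathcal{D}$ is the set of deep components, then $H^2(H;\Z H)\cong\ker(\Z[\mathcal{D}]\to\Z)$, and this module is non-zero.
\end{enumerate}
Consequently, $H$ and the stabilizers of orbit representatives in $\mathcal{D}$ form an orientable $\PD_3$ pair with non-empty boundary. If $H$ is a surface group, then $|\mathcal{D}|=2$.
\end{proposition}

\begin{proof}
By Strebel's theorem \cite{Str}, $H$ has cohomological dimension at most $2$. As it is one-ended and of type $\FP_2$, it is of type $\FP$, and $H^i(H;\Z H)\ne0$ exactly when $i=2$. Let $B_*$ be a resolution by finitely generated free $\Z H$-modules. Choose $H$-equivariant homotopy inverses $i:B_*\to C_*$ and $p:C_*\to B_*$, with $1-ip=\partial s+s\partial$.

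For large $R$, define an equivariant map $\theta_R:\tilde H_0(Y_R)\to H^2(H;\Z H)$ as follows. Write a reduced $0$-cycle $y$ of $Y_R$ as $\partial w$ in $X$, and put $\theta_R[y]=[i^*\Psi w]$. This is a well-defined cohomology class because $H_1(X)=0$ and the image of $i$ has bounded depth in degrees at most $3$. These maps are compatible as $R$ increases.

Each $\theta_R$ is onto. Given a finitely supported $2$-cocycle $\beta$ on $B_*$, truncate $p^*\beta$ at a very large depth to get $\omega\in C^2$. Then $\delta\omega$ has very large depth. So $y=\partial\Phi\omega$ lies in $Y_R$, and $\theta_R[y]=[i^*\omega]=[\beta]$.

If $R'$ is much larger than $R$, then $\ker\theta_{R'}$ dies in $\tilde H_0(Y_R)$. Indeed, let $y=\partial w$ lie in $Y_{R'}$, put $\omega=\Psi w$, and suppose that $i^*\omega=\delta\eta$. Then
$$\omega-\delta(p^*\eta+s^*\omega)=s^*\Psi y.$$
By choosing $R'$ large, we make the right side vanish up to any prescribed depth. Truncating $p^*\eta+s^*\omega$ gives $\alpha\in C^1$ such that $\omega-\delta\alpha$ also vanishes up to that depth. So $y=\partial\big(\Phi(\omega-\delta\alpha)+\sigma y\big)$ bounds in $Y_R$.

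Thus, for all large $R'$, the map $\theta_R$ sends the image of $\tilde H_0(Y_{R'})$ isomorphically onto $H^2(H;\Z H)$. These nested images are therefore equal and non-zero. It follows that the components of $Y_R$ meeting $Y_{R'}$ are exactly the deep ones, which gives (2) and the first part of (1). The second part of (1) follows because the isomorphisms in (2) are compatible. The consequences follow from Section \ref{pairsection}.
\end{proof}

\section{Finitely generated subgroups are of type $\FP_2$}\label{coherence}

\begin{theorem}\label{fp2}
Let $H$ be a finitely generated subgroup of an orientable $\PD_3$ group $G$. If $\Z H$ embeds in a division ring $\mathbb{D}$, then $H$ is of type $\FP_2$.
\end{theorem}

\begin{proof}
It suffices to treat the one-ended factors, so we assume that $H$ is one-ended. We only consider radii $R$ large enough that $N_R$ is connected. By Brown's criterion \cite{Bro}, it suffices to find for each $R$ an $R'$ such that $H_1(N_R)\to H_1(N_{R'})$ is zero.

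\medskip
{\bf Step I.} {\it For each $R$ there is $R'$ such that, if $\alpha\in C^1$ is a cocycle on $N_{R'}$, then $\alpha=\delta f$ on $N_R$ for some $f\in C^0$.}

The module $C_1(N_R)$ is finitely generated and free over $\Z H$. We view it as $(\Z H)^m\subset\mathbb{D}^m$. The left $\mathbb{D}$-span of the $1$-cycles of $N_R$ is spanned by finitely many cycles $z_1,\dots,z_k$. Choose $R'\ge R$ so that they all bound in $N_{R'}$.

The formula $\hat\alpha(z)=\sum_{h\in H}\alpha(h^{-1}z)h$ defines a $\Z H$-linear map $C_1(N_R)\to\Z H$, which extends to a $\mathbb{D}$-linear map $\mathbb{D}^m\to\mathbb{D}$. It kills every $z_j$, so it kills all cycles. Hence $\alpha=\delta f$ on $N_R$ for some function $f$. Since $N_R$ is one-ended and $\alpha$ has finite support, $f$ is constant outside a finite set. We subtract this constant and extend $f$ by zero.

\medskip
{\bf Step II.} {\it For each $R$ there is $R'$ such that $H_1(Y_{R'})\to H_1(Y_R)$ is zero.}

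Let $z$ be a $1$-cycle in $Y_{R'}$, and write $\Psi z=\delta\alpha$. Then $\alpha$ is a cocycle up to depth $R'$ minus a constant. If $R'$ is large, Step I lets us subtract a coboundary so that $\alpha$ vanishes up to any prescribed depth. Then \eqref{fill} shows that $z$ bounds in $Y_R$.

\medskip
{\bf Step III.} {\it For each $R$ there is $R'$ with the following property. If an integer-valued function on the vertices of $Y_R$ has finitely supported coboundary in $Y_R$, then it agrees outside a finite set with a function whose coboundary in $Y_R$ is supported in $N_{R'}$.}

Every component of $Y_R$ is adjacent to $N_R$, so there are finitely many $H$-orbits of components. It suffices to treat one component $Y$, with stabilizer $L<H$. Let $\partial Y$ be the set of its vertices adjacent to $N_R$. This is a finite union of $L$-orbits.

We first check that $L$ is finitely generated. Consider the edges of $X$ with exactly one endpoint in $Y$, and join two of them if they lie in a common triangle. Each component of the resulting graph is the support of a mod $2$ cocycle, which is the coboundary of a function since $H_1(X)=0$. Both $Y$ and the subcomplex on the remaining vertices are connected, so this function is constant on each of them. Hence the graph has only one component. Since $L$ acts freely and cocompactly on it, $L$ is finitely generated.

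Call a set of vertices of $Y$ a {\it cut} if its coboundary in $Y$ is finite. The functions under consideration are integer combinations of indicator functions of cuts. So it suffices to show that the Boolean ring of cuts modulo finite sets is generated by finitely many $L$-orbits. We can then choose $R'$ so that $N_{R'}$ contains the coboundaries of these generators.

A cut meeting $\partial Y$ in a finite set has finite coboundary in $X$ and misses the infinite set $N_R$. Since $X$ is one-ended, such a cut is finite. Therefore a cut is determined modulo finite sets by its intersection with $\partial Y$ modulo finite sets.

By Dicks--Dunwoody \cite[Theorem II.2.20]{DD}, the ring of cuts is generated by an increasing union of $L$-invariant nested families $\mathcal{E}_1\subset\mathcal{E}_2\subset\cdots$. Each $\mathcal{E}_n$ is the edge set of an $L$-tree $T_n$, and its cuts are the preimages of half-trees under an equivariant map from the vertices of $Y$ to those of $T_n$. The edge stabilizers are finite, hence trivial.

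Let $U$ be a half-tree. Since edge stabilizers are trivial, the set $\{g\in L\mid gv\in U\}$ changes by a finite set when the vertex $v$ is changed. As $\partial Y$ is a finite union of orbits, this set determines the corresponding cut modulo finite sets. If $L$ fixes a vertex, all cuts in $\mathcal{E}_n$ are therefore finite or cofinite. Otherwise, the same holds for edges outside the minimal subtree. Also, a vertex of valence two in the minimal subtree has trivial stabilizer, so its two edges give the same cut modulo finite sets and complementation.

By Grushko's theorem, a minimal $L$-tree with trivial edge stabilizers has, up to subdivision, a number of edge orbits bounded in terms of the rank of $L$. This bound is independent of $n$. So $\bigcup_n\mathcal{E}_n$ represents only finitely many orbits modulo finite sets, as required.

\medskip
{\bf Step IV.} Let $z$ be a $1$-cycle in $N_R$, and write $\Psi z=\delta\alpha$. Then $\alpha$ is a cocycle on some $Y_{R_1}$. By Step II, it is the coboundary of a function on some $Y_{R_2}$. By Step III, after subtracting the coboundary of a finitely supported function, $\alpha$ is supported in some $N_{R_3}$. The radii $R_1,R_2,R_3$ do not depend on $z$. By \eqref{fill}, $z$ bounds in some $N_{R'}$ with $R'$ independent of $z$.
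\end{proof}

\section{A technical result on surface subgroups}\label{walls}

We keep the notation of Section \ref{coarse}. For $Z,Z'\subset\Gamma$, we write $Z\preceq Z'$ if $Z$ lies in a bounded neighborhood of $Z'$.

\begin{definition}
A {\it half-space} for a surface group $S<G$ is an $S$-invariant set $D\subset\Gamma$ with $S$-finite coboundary, such that $D\not\preceq S$ and $D^c\not\preceq S$. The partition $W=\{D,D^c\}$ is a {\it wall}. Its {\it support} $|W|$ is the set of endpoints of edges between $D$ and $D^c$.

A set $Z$ {\it crosses} $W$ if $Z\not\preceq D$ and $Z\not\preceq D^c$. A wall $W'$ crosses $W$ if $|W'|$ does.
\end{definition}

The support is at finite Hausdorff distance from $S$. By Proposition \ref{kk}, each of $D$ and $D^c$ contains one of the two deep components for $S$. If $H$ is as in Proposition \ref{kk}, then each of its deep components is a half-space for its stabilizer in $H$. We call the resulting walls the {\it peripheral walls} of $H$.

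The goal of this section is the following.

\begin{proposition}\label{technical}
Suppose that $G$ is almost coherent. Let $\phi:\Gamma\to\Z$ be a surjection, and let $a\in\Gamma$ satisfy $\phi(a)\ne0$. Then there is a wall $P$ that is crossed by $\langle a\rangle$, and is not crossed by $gP$ for any $g\in\Gamma$.
\end{proposition}

We begin with two lemmas.

\begin{lemma}\label{sides}
Let $W=\{D,D^c\}$ and $W'$ be walls, with surface groups $S$ and $S'$.
\begin{enumerate}
\item If $|W'|\preceq D^c$ and $Z\preceq D$, then $Z$ does not cross $W'$. In particular, crossing is a symmetric relation on walls.
\item If $W'$ crosses $W$, then $S\cap S'$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $R$, the deep component of $Y_R$ for $S$ that lies in $D$ is disjoint from $|W'|$. Being connected, it lies in one side of $W'$. By Proposition \ref{kk} (1), $D$ lies in a bounded neighborhood of this component. This proves the first statement of (1), and symmetry is the case $Z=|W|$.

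If $S\cap S'$ is finite, then by coarse intersections $D\cap S'$ has finite coboundary in a Cayley graph of $S'$. Since $S'$ is one-ended, this set is finite or cofinite in $S'$. So $W'$ does not cross $W$.
\end{proof}

Let $\Lambda=\ker\phi$ and $\Lambda_0=\Lambda\cap G$. The next lemma says that the class dual to $\phi$ is a combination of surface subgroups.

\begin{lemma}\label{dual}
Under the hypotheses of Proposition \ref{technical}, there are half-spaces $D_1,\dots,D_l$ for surface groups $S_j<\Lambda_0$, integers $m_j$, and a function $h:\Gamma\to\Z$, such that
\begin{equation}\label{sum}
\delta h=\sum_{j=1}^l m_j\sum_{g\in\Lambda_0/S_j}\delta 1_{gD_j}.
\end{equation}
Moreover, for some $b>0$, we have $h=1$ where $\phi>b$, and $h=0$ where $\phi<-b$.
\end{lemma}

\begin{proof}
The cocycle $\delta1_{\{\phi>0\}}$ represents a class in $H_2(\Lambda_0)$. By \eqref{htwo}, it suffices to express this class as a combination of classes of half-spaces.

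Partition the support of this cocycle into components, where two edges are adjacent if they lie in a common triangle. There are finitely many $\Lambda_0$-orbits of components. Fix one of them. Its stabilizer $C<\Lambda_0$ acts cofinitely on it, so $C$ is finitely generated. The restriction of our cocycle to this component is a cocycle, hence equals $\delta f$ for some function $f$. Orient its edges in the direction of increasing $\phi$. Adjacent edges share a tail or share a head, so $f$ is constant on the set of tails. Hence $f$ is $C$-invariant. It suffices to treat the class $[\delta f]\in H_2(C)$.

Let $C_1,\dots,C_k$ be the one-ended factors of $C$. Then $H_2(C)=\bigoplus_iH_2(C_i)$. So there are $C_i$-invariant cocycles $\delta f_i$ with $C_i$-finite support such that
\begin{equation}\label{grushko}
\sum_i\sum_{g\in C/C_i}\delta(gf_i)
\end{equation}
is the coboundary of a $C$-invariant function.

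We claim that each $f_j$ is $C_j$-invariant. Fix $x\in C_j$. The sum \eqref{grushko} vanishes on a path from $1$ to $x$. Group its terms into $C_j$-orbits. The term $\delta f_j$ contributes $f_j(x)-f_j(1)$. For every other term, $C_j\cap gC_ig^{-1}$ is trivial, so its orbit contributes
$$\sum_{y\in C_j}\big(u(yx)-u(y)\big),\qquad\text{where }u=(gf_i)|_{C_j}.$$
By coarse intersections, $u$ has finitely supported coboundary in a Cayley graph of $C_j$. Since $C_j$ is one-ended, $u$ is constant outside a finite set, and this contribution is zero. So $f_j(x)=f_j(1)$, which proves the claim.

The group $C_j$ is of type $\FP_2$ and has infinite index in $G$, so Proposition \ref{kk} applies. For large $R$, the invariant function $f_j$ is constant on each deep component, and the remaining vertices form a $C_j$-finite set. So $[\delta f_j]$ is an integer combination of the classes of the peripheral walls of $C_j$.
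\end{proof}

The following proof uses components of the crossing relation, an idea taken from the algebraic regular neighborhoods of Scott and Swarup \cite{SS2}.

\begin{proof}[Proof of Proposition \ref{technical}]
Let $W_j=\{D_j,D_j^c\}$ be the walls from Lemma \ref{dual}, and let
$$\mathcal{W}_n=\{gW_j\mid \phi(g)=n,\ 1\le j\le l\}.$$
A finite subset of $\Gamma$ meets the supports of only finitely many walls in $\bigcup_n\mathcal{W}_n$. There is $\rho$ such that any two points of one of these supports are joined by a sequence in that support with steps of length at most $\rho$. Also, $\phi-n$ is uniformly bounded on the supports of walls in $\mathcal{W}_n$.

So we can choose $N$ with the following property. If $|n|>N$, then each support of a wall in $\mathcal{W}_n$ is contained in one side of each wall in $\mathcal{W}_0$, and on this support $h$ equals $1$ if $n>N$ and equals $0$ if $n<-N$. Put $\mathcal{W}=\bigcup_{|n|\leq N}\mathcal{W}_n$.

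\medskip
{\bf Step I. A one-ended subgroup.}
Form the graph with vertex set $\mathcal{W}$ in which crossing walls are adjacent. The supports of crossing walls come within distance $\rho$ of each other, so $\Lambda_0$ acts on this graph with finitely many orbits of vertices and edges. The vertex stabilizers are virtually surface groups.

Let $\mathcal{C}$ be a component, and let $H<\Lambda_0$ be its stabilizer. Then $H$ is finitely generated, and it is at finite Hausdorff distance from $|\mathcal{C}|=\bigcup_{W\in\mathcal{C}}|W|$.

Suppose that $H$ acts on a tree with trivial edge stabilizers. The stabilizer of each $W\in\mathcal{C}$ is one-ended, so it fixes a unique vertex. By Lemma \ref{sides} (2), this vertex is the same for all $W\in\mathcal{C}$, so $H$ fixes it. By Stallings' theorem, $H$ is one-ended. Since $H<\Lambda_0$ has infinite index in $G$, it has peripheral walls.

\medskip
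{\bf Step II.} {\it If a wall $U=\{D,D^c\}$ crosses no member of $\mathcal{C}$, then it crosses no peripheral wall of $H$.}

Peripheral walls have their supports in a bounded neighborhood of $|\mathcal{C}|$. So it suffices to show that $|\mathcal{C}|$ does not cross $U$. This is clear if $\mathcal{C}$ has one member.

Otherwise, Lemma \ref{sides} (1) shows that adjacent members $W,W'$ cannot satisfy both $|W|\preceq D$ and $|W'|\preceq D^c$. After renaming the sides, every $W\in\mathcal{C}$ therefore satisfies $|W|\preceq D^c$ and $|W|\not\preceq D$. If $|W|$ meets $D$, it then meets both sides, so it comes within distance $\rho$ of $|U|$. The walls of $\bigcup_n\mathcal{W}_n$ that come this close fall into finitely many orbits under the surface group of $U$. The supremum over $|W|$ of the distance to $D^c$ is constant on each such orbit. So it is uniformly bounded for $W\in\mathcal{C}$, and $|\mathcal{C}|\preceq D^c$.

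\medskip
{\bf Step III.} {\it A peripheral wall $P$ of $H$ crosses none of its $\Gamma$-translates.}

No member of $\mathcal{C}$ crosses $P$, since $|\mathcal{C}|\preceq H$. By Step II, no other member of $\mathcal{W}$ crosses $P$.

Suppose that $P$ crosses both $W_+\in\mathcal{W}_n$ with $n>N$ and $W_-\in\mathcal{W}_{n'}$ with $n'<-N$. The function $h$ takes different values on $|W_+|$ and $|W_-|$. So by \eqref{sum}, some wall $\{D,D^c\}\in\mathcal{W}_0$ has $|W_+|\subset D$ and $|W_-|\subset D^c$. Since $P$ does not cross this wall, we have $|P|\preceq D$ or $|P|\preceq D^c$. Either case contradicts Lemma \ref{sides} (1).

Thus $P$ crosses no member of $\bigcup_{n\leq N}\mathcal{W}_n$, or no member of $\bigcup_{n\geq -N}\mathcal{W}_n$. The two cases are symmetric, so assume the first. If $\phi(g)\geq0$, then $gP$ crosses no member of $\mathcal{W}$, so by Step II it does not cross $P$. If $\phi(g)<0$, we apply this to $g^{-1}$ and use the symmetry of crossing.

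\medskip
{\bf Step IV. The choice of $\mathcal{C}$ and $P$.}
Take an $a$-periodic bi-infinite edge path through $\langle a\rangle$. Along its two ends, $\phi$ tends to $+\infty$ and $-\infty$. So it meets the supports of only finitely many walls in $\mathcal{W}_0$. By \eqref{sum}, one of these walls, say $W$, separates the two ends.

Let $\mathcal{C}$ be the component containing $W$, and take $R$ large with $|W|\subset N_R$. Since $H<\ker\phi$, each end of the path eventually lies in a deep component of $Y_R$. These two components lie in different sides of $W$, so they are distinct. Hence $\langle a\rangle$ crosses the peripheral wall $P$ given by either of them.
\end{proof}

\section{Cutting Poincar\'e pairs}\label{cutting}

\subsection{Cutting along discs}
Loop theorems for Poincar\'e pairs are known; see \cite{CG,Cri}. We give a proof that also provides the tree needed for Lemma \ref{cut}.

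\begin{proposition}\label{disc}
Let $(K,\Sigma)$ be a Poincar\'e pair in which some component of $\Sigma$ is not $\pi_1$-injective. Then it can be cut along a disc whose boundary is essential in $\Sigma$.
\end{proposition}

\begin{proof}
Let $A=\pi_1(K)$, which is non-trivial. Under duality, the restriction map
\begin{equation}\label{restrict}
H^1(K;\Z A)\to H^1(\Sigma;\Z A)
\end{equation}
corresponds to the boundary map $H_2(\tilde K,\tilde\Sigma)\to H_1(\tilde\Sigma)$. So it is an isomorphism.

\medskip
{\bf Step I. A simple loop.}
The intersection form on $H_1(\tilde\Sigma)$ is given by cup product, followed by the invariant pairing $\Z A\otimes\Z A\to\Z$ for which $A$ is orthonormal, and evaluation on $[\Sigma]$. It vanishes, since the classes extend over $K$ and $[\Sigma]=\partial\mu$. So $\tilde\Sigma$ is planar.

By Maskit's theorem \cite{Mas}, the subgroup defining a regular planar cover of a closed surface is normally generated by powers of simple loops. Since $A$ is torsion-free, some essential simple closed curve $\gamma\subset\Sigma$ is null-homotopic in $K$. A lift $\tilde\gamma$ is non-zero in $H_1(\tilde\Sigma)$, since otherwise it would bound a disc by planarity.

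\medskip
{\bf Step II. A forest.}
Let $\Theta$ be the dual graph of the lifts of $\gamma$ in $\tilde\Sigma$, with edges oriented by a coorientation of $\gamma$. Its edge set $E$ is a free orbit, so $\Z[E]\cong\Z A$. By \eqref{restrict}, the class dual to $\tilde\gamma$ extends to a non-zero class $\tau\in H^1(A;\Z[E])$. A cocycle representing $\tau$ defines an affine action of $A$ on $\Z[E]$ with no fixed point. Since $\tau$ restricts to the dual of $\tilde\gamma$, there is an equivariant map $f$ from the vertices of $\Theta$ to this affine space with
$$f(\text{head of }e)-f(\text{tail of }e)=e\qquad\text{for all }e\in E.$$
Let $T$ be obtained from $\Theta$ by identifying vertices with the same image. Each coordinate changes along exactly one edge, so $T$ is a forest. For finite $E'\subset E$, projection to $\Z[E']$ gives a forest $T_{E'}$ with edge set $E'$.

\medskip
{\bf Step III. The forest is a tree.}
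We first show that $T_{E'}$ is connected. Let $u:\Z[E]\to\{0,1\}$ be the indicator function of the points that project to vertices of one chosen component. Then $u\circ f$ is constant on each component of $\Theta$.

For $x\in\Z[E]$, define $\hat u(x):A\to\Z$ by $\hat u(x)(g)=u(g^{-1}x)$. Since $u$ depends on finitely many coordinates, $\hat u(x)-\hat u(y)$ has finite support for all $x,y$. So $\hat u$ maps equivariantly to one coset of $\Z A$ in $\Z^A$, and this coset defines a class in $H^1(A;\Z A)$. Its restriction to $\Sigma$ is represented by $\delta(\hat u\circ f)=0$. By \eqref{restrict} the class is zero, so the coset contains a constant function $c$.

Thus, for each vertex $v$ of $\Theta$, we have $u(f(gv))=c$ for all but finitely many $g\in A$. The component of $v$ has infinite stabilizer, since $\tilde\Sigma$ has no compact component. Hence $u(f(v))=c$ for all $v$, and $T_{E'}$ is connected.

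Now let $x,y$ be vertices of $T$, and let $E_0$ be the support of $y-x$. For every finite $E'\supset E_0$, the geodesic between their images in $T_{E'}$ consists of the edges of $E_0$, in the same order as in $T_{E_0}$. Points that agree in every finite set of coordinates are equal, so these edges form a path from $x$ to $y$ in $T$. So $T$ is a tree, and Lemma \ref{cut} applies with $\Omega$ a disc.
\end{proof}

\subsection{Cutting incompressible pairs}

\begin{proposition}\label{surface}
An incompressible Poincar\'e pair $(K,\Sigma)$ with locally indicable fundamental group can be cut along a compact surface, as in Lemma \ref{cut}.
\end{proposition}

\begin{proof}
Let $A=\pi_1(K)$, and let $S_1,\dots,S_k$ be the boundary subgroups, where $k\geq0$.

\medskip
{\bf Step I. The reflection group.}
Put
$$\Gamma=\langle A,r_1,\dots,r_k\mid r_i^2=1,\ [r_i,S_i]=1\rangle.$$
Let $G$ be the kernel of the map $\Gamma\to\Z/2$ that kills $A$ and sends each $r_i$ to the generator. Then $G=A$ if $k=0$, and $G$ is the double otherwise. So $G$ is an orientable $\PD_3$ group. Killing the $r_i$ retracts $\Gamma$ onto $A$. The kernel of $G\to A$ acts freely on the Bass--Serre tree of the double, so it is free. Hence $G$ is locally indicable. By \cite{JL} and Theorem \ref{fp2}, it is almost coherent.

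We call the conjugates of the $r_i$ {\it reflections}. By Bass--Serre theory, $\Gamma$ acts with inversions on a tree $T'$ with vertex set $\Gamma/A$. Each reflection inverts exactly one edge, and the stabilizer of this edge is the centralizer of the reflection. Every non-trivial finite subgroup of $\Gamma$ is generated by one reflection.

Let $o$ be the vertex with stabilizer $A$, and let $\mathcal{R}$ be the set of $A$-conjugates of the $r_i$. The elements $r\in\mathcal{R}$ correspond to the edges at $o$, and also to the components $\tilde\Sigma_r$ of $\tilde\Sigma$. The centralizer of $r$ is $S_r\times\langle r\rangle$, where $S_r<A$ is the stabilizer of $\tilde\Sigma_r$. If $k\geq1$, then $|\mathcal{R}|\geq2$, because the dualizing module of $A$ is non-zero. So $T'$ has no leaves, and
$$D_r=\{g\in\Gamma\mid go\text{ and }o\text{ lie on the same side of the edge inverted by }r\}$$
is a half-space for $S_r$.

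\medskip
{\bf Step II. A splitting of $\Gamma$.}
Choose a surjection $\phi:A\to\Z$ and an element $a\in A$ with $\phi(a)\ne0$. Extend $\phi$ to $\Gamma$ by the retraction. Let $P$ be the wall given by Proposition \ref{technical}, with surface group $S_P$.

We use the following theorem of Scott and Swarup \cite[Theorem 2.8]{SS1}. Suppose that a finitely generated group has a non-trivial almost invariant subset over a finitely generated subgroup, and that this subset crosses none of its translates. Then the group splits over a commensurable subgroup, and one side of the splitting is equivalent to the given subset. By Lemma \ref{sides} (1), walls that do not cross in our sense do not cross in theirs.

So $\Gamma$ acts on a tree $T$ whose edge stabilizers are commensurable with conjugates of $S_P$. Since $\langle a\rangle$ crosses $P$, the element $a$ fixes no point of $T$. Let $T_A$ be the minimal subtree of $A$, and fix an edge $e$ of $T_A$.

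The group $S_P$ is not commensurable with any $gS_rg^{-1}$. Otherwise, by Proposition \ref{kk}, one side of $P$ would agree with $gD_r$ outside a bounded neighborhood of $|P|$. This is impossible, because $\langle a\rangle$ fixes $o$ and so lies in $gD_r$ or in its complement.

Hence $\Gamma_e$ has no non-trivial finite normal subgroup. By the theorems of Bieberbach--Zassenhaus and Kerckhoff \cite{Ker}, it acts faithfully, properly and cocompactly by isometries on a plane $\Pi$, which is Euclidean or hyperbolic.

\medskip
{\bf Step III. Curves on $\Sigma$.}
For $r\in\mathcal{R}$, let $T_r\subset T_A$ be the minimal subtree of $S_r$, or a fixed vertex if there is one. We choose these equivariantly. Let $\mathcal{R}_e$ be the set of $r\in\mathcal{R}$ with $e\subset T_r$.

Let $r\in\mathcal{R}_e$. The fixed tree of $r$ is non-empty and $S_r$-invariant, so it contains $T_r$. Thus $r\in\Gamma_e$. Since $S_r$ is one-ended, $S_r\cap\Gamma_e$ is infinite. So the involution $r$ has infinite centralizer in $\Gamma_e$, and it acts on $\Pi$ as the reflection in a line $\ell_r$. The stabilizer of $\ell_r$ in $A_e=A\cap\Gamma_e$ is the centralizer of $r$ in $A_e$, which is $S_r\cap\Gamma_e$. This group is therefore infinite cyclic. Distinct lines $\ell_r$ are disjoint, because finite subgroups of $\Gamma$ have order at most two.

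The same argument applies to all edges of $T_A$. So $S_r$ acts on $T_r$ with cyclic edge stabilizers. A minimal action of a surface group on a tree with cyclic edge stabilizers is dual to a family of disjoint essential simple closed curves, where parallel curves are allowed. This is \cite[Theorem III.2.6]{MS} in the hyperbolic case, and for a torus the tree is a line.

Let $T_1$ be obtained from $T_A$ by collapsing all edges outside the orbit $Ae$. By minimality, $A$ has no fixed point in $T_1$. Let $\gamma\subset\Sigma$ be the union of the curves dual to edges in $Ae$. Then condition (2) of Lemma \ref{cut} holds for $T_1$. The lifts of $\gamma$ lying over $e$ consist of one line in $\tilde\Sigma_r$ for each $r\in\mathcal{R}_e$, with stabilizer $S_r\cap\Gamma_e$. So their union is $A_e$-equivariantly homeomorphic to $\bigcup_{r\in\mathcal{R}_e}\ell_r$.

\medskip
{\bf Step IV. The lines bound a common region.}
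Fix $x\in\Pi$ and $r\in\mathcal{R}_e$. By coarse intersections, the coboundary of $D_r\cap\Gamma_e$ in a Cayley graph of $\Gamma_e$ is carried by $g\mapsto gx$ into a bounded neighborhood of $\ell_r$. So $1_{D_r}(g)$ is constant on those $g\in\Gamma_e$ for which $gx$ lies far inside a given half-plane of $\ell_r$. Since $r$ exchanges the half-planes and exchanges $D_r$ with $D_r^c$, the two constants differ. Let $\Pi_r$ be the closed half-plane where the constant is $1$.

Let $r'\in\mathcal{R}_e$ be different from $r$. The edges of $T'$ inverted by $r$ and $r'$ both contain $o$, so $(r'r)^n\in D_r$ for all $n>0$. The element $r'r$ is not parabolic on $\Pi$, by cocompactness, so it translates along a common perpendicular from $\ell_r$ towards $\ell_{r'}$. Hence $\ell_{r'}\subset\Pi_r$.

It follows that $\Omega=\bigcap_{r\in\mathcal{R}_e}\Pi_r$ is a convex subsurface of $\Pi$, whose boundary is the locally finite union $\bigcup_{r\in\mathcal{R}_e}\ell_r$. Here $\Omega=\Pi$ if $\mathcal{R}_e$ is empty. Since $gD_r=D_{grg^{-1}}$ for $g\in A$, the group $A_e$ preserves $\Omega$. It acts freely because it is torsion-free. So Lemma \ref{cut} applies to $T_1$ and $\Omega$.
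\end{proof}

\section{Locally indicable Poincar\'e pairs are $3$-manifolds}\label{hierarchy}

\begin{theorem}\label{realize}
Every Poincar\'e pair with locally indicable fundamental group is realizable.
\end{theorem}

We first prove a version of Kneser--Haken finiteness, following Dunwoody's counting argument \cite{Dun}. A vertex of a graph of groups is a {\it product vertex} if it has degree two and both edge inclusions at it are isomorphisms.

\begin{lemma}\label{haken}
For each orientable $\PD_3$ group $G$, there is a constant $c(G)$ with the following property. If $G$ acts cocompactly on a tree $T$ with no leaves, and all edge stabilizers are surface groups, then all but at most $c(G)$ vertices of the quotient graph of groups are product vertices.
\end{lemma}

\begin{proof}
Choose an equivariant map $\psi$ from the vertices of $X$ to those of $T$. Call a vertex of $T$ {\it special} if it is the image of a vertex of $X$, or the median of the images of the vertices of a triangle. The number of orbits of special vertices is bounded in terms of $X$. We claim that every other vertex $v$ has valence two.

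For an edge $e$ at $v$, let $D_e$ be the set of vertices of $X$ mapped into the branch at $v$ through $e$. These sets partition the vertices of $X$, and no triangle meets three of them. The coboundary of $D_e$ is $G_e$-finite. Every branch is unbounded and the action is cocompact, so no $D_e$ lies in a bounded neighborhood of $G_v$. In particular, $\delta1_{D_e}$ represents a non-zero class in $H_2(G_e)$.

Fix $e$. For another edge $e'$ at $v$, the part of $\delta1_{D_e}$ supported on edges between $D_e$ and $D_{e'}$ is a cocycle. It represents a class in $H_2(G_e\cap G_{e'})$, and $[\delta1_{D_e}]$ is a finite sum of images of such classes. Subgroups of infinite index in $G_e$ are free. So for some $e'$, the group $J=G_e\cap G_{e'}$ has finite index in $G_e$, and hence also in $G_{e'}$. Now $D_e$, $D_{e'}$ and the complement of their union all have $J$-finite coboundary. A third edge at $v$ would give three deep components for the surface group $J$, contradicting Proposition \ref{kk}. This proves the claim.

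A vertex of valence two gives a product vertex unless its stabilizer exchanges the two edges. In that case it gives a leaf of the quotient graph whose edge group has index two. Such leaves yield linearly independent homomorphisms $G\to\Z/2$, so their number is at most $\dim H^1(G;\Z/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
Call a Poincar\'e pair {\it bad} if it has locally indicable fundamental group and is not realizable. Suppose that a bad pair exists.

\medskip
{\bf Step I. An infinite sequence of pairs.}
By Lemma \ref{cut}, whenever a bad pair is cut, some piece is bad. Cutting along a disc as in Proposition \ref{disc} decreases the sum of the squares of the genera of the boundary components. Pairs with trivial group are realizable. So finitely many such cuts lead from any bad pair to an incompressible bad pair, which can be cut again by Proposition \ref{surface}.

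We obtain incompressible bad pairs $(K_n,\Sigma_n)$ for $n\geq1$, with $\Sigma_n\ne\emptyset$, such that $A_{n+1}=\pi_1(K_{n+1})$ has infinite index in $A_n=\pi_1(K_n)$. At each cut, we insert a collar on the boundary of the chosen piece. Let $L_n$ be the union of the collars, the products $F\times[0,1]$, and the discarded pieces that arise between $K_n$ and $K_{n+1}$. Then
$$K_n\simeq L_n\cup_{\Sigma_{n+1}}K_{n+1},$$
where $\Sigma_n$ maps to $L_n$. The fundamental class of $K_n$ restricts to that of $K_{n+1}$.

\medskip
{\bf Step II. Splittings of one group.}
Let $G$ be the group of the double of $(K_1,\Sigma_1)$, and let $K_1'$ be the second copy of $K_1$. For every $m$, the double is homotopy equivalent to
$$K_1'\cup_{\Sigma_1}L_1\cup_{\Sigma_2}\cdots\cup_{\Sigma_{m-1}}L_{m-1}\cup_{\Sigma_m}K_m.$$
Each component of $\Sigma_n$ is $\pi_1$-injective in $K_n$, hence in the double. So this is a decomposition of $G$ as a finite graph of groups $Q$ with surface edge groups.

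Its Bass--Serre tree has no leaves. Indeed, a leaf would come from a vertex space with just one adjacent surface, whose inclusion is an isomorphism on $\pi_1$. That surface would be non-zero in the second homology of the vertex space. But it is the boundary of the restriction of the fundamental class of the double.

\medskip
{\bf Step III. The contradiction.}
The spaces $K_n$ correspond to connected subgraphs $Q\supset Q_1\supset\cdots\supset Q_m$, and the fundamental group of the graph of groups $Q_n$ is $A_n$. The first Betti number of the underlying graph of $Q_n$ is at most $b_1(G)$. By Lemma \ref{haken}, $Q_n$ contains at most $c(G)$ non-product vertices of $Q$.

Both numbers are non-increasing in $n$. If $m>b_1(G)+c(G)+1$, there is therefore an $n$ for which both are the same for $Q_n$ and $Q_{n+1}$. Then $Q_n$ is obtained from $Q_{n+1}$ by attaching trees whose new vertices are product vertices of $Q$. Hence $A_n=A_{n+1}$, which contradicts Step I.
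\end{proof}

\section{Characterizations of $3$-manifold groups}\label{final}

We need one more lemma, which adapts an argument of Howie and Short \cite{HS} for $3$-manifolds.

\begin{lemma}\label{indicable}
Let $H$ be an almost coherent subgroup of an orientable $\PD_3$ group $G$. If $H$ has infinite index in $G$, or if $H$ is indicable, then $H$ is locally indicable.
\end{lemma}

\begin{proof}
Let $H'<H$ be finitely generated and non-trivial. If $H'$ has finite index in $G$, then $H$ is indicable, and so is its finite-index subgroup $H'$. Otherwise, $H'$ is free or maps onto a one-ended factor $H''$. By Proposition \ref{kk}, $H''$ is the group of an incompressible pair $(K,\Sigma)$ with $\Sigma\ne\emptyset$. By duality, the image of $H_1(\Sigma;\mathbb{Q})$ in $H_1(K;\mathbb{Q})$ has dimension $\frac12b_1(\Sigma)>0$. So $H'$ is indicable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
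If $k=0$, then $A$ is an indicable orientable $\PD_3$ group. If $k\geq1$, then $A$ has infinite index in its double. In both cases, Theorem \ref{fp2} shows that $A$ is almost coherent, and Lemma \ref{indicable} shows that it is locally indicable. Now apply Theorem \ref{realize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scott}]
By Theorem \ref{fp2} and Proposition \ref{kk}, each one-ended factor of $H$ is the group of an orientable $\PD_3$ pair with non-empty boundary. By Theorem \ref{pairs}, it is the group of a compact $3$-manifold with boundary. We take the boundary connected sum of these manifolds and a handlebody.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{sun} gives (1)$\Rightarrow$(2). Free groups are locally indicable, and local indicability is closed under extensions, so (2)$\Rightarrow$(3). These implications and the linearity theorem \cite{Wise,WY} give (1)$\Rightarrow$(5).

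If (3) holds, then $G$ has an orientable finite-index subgroup whose group ring embeds in a division ring, by \cite{JL}. The same is true if (5) holds. Indeed, $G$ is finitely generated, so it embeds in $\mathrm{GL}_n(\Z_p)$ for some odd prime $p$ by Cassels' embedding theorem \cite{Cas}. The first congruence subgroup is a uniform pro-$p$ group. Its completed group algebra is a Noetherian domain \cite[Chapter 7]{DDMS}, and so embeds in a division ring. Almost coherence passes to overgroups of finite index. So Theorem \ref{fp2} gives (3)$\Rightarrow$(4) and (5)$\Rightarrow$(4).

Assume (4), and choose an orientable, indicable, normal subgroup $G_0$ of finite index in $G$. By Lemma \ref{indicable} and Theorem \ref{realize}, $G_0=\pi_1(M)$ for a closed, orientable, aspherical $3$-manifold $M$. This manifold is irreducible by the Poincar\'e conjecture, and $b_1(M)>0$, so it is Haken. By Zimmermann's realization theorem \cite{Zim}, a torsion-free finite extension of the group of a closed orientable Haken $3$-manifold is the group of a closed aspherical $3$-manifold. Since $\PD_3$ groups are torsion-free, (1) follows.
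\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}]
The exterior of a non-trivial knot is aspherical with incompressible boundary. Its group is normally generated by a meridian and is locally indicable (\cite{HS}).

Conversely, Theorem \ref{realize} realizes $(A,\{S\})$ by a compact orientable $3$-manifold $M$ with one incompressible torus boundary. A primitive root in $S$ of the given normal generator also normally generates $A$. Dehn filling $M$ along this slope gives a simply connected closed $3$-manifold, which is $S^3$ by the Poincar\'e conjecture. So $M$ is a knot exterior, and the knot is non-trivial because $\partial M$ is incompressible.
\end{proof}

\end{document}
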